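\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\P{\mathsf P}\def\E{\mathsf E}
\def\M{\mathsf M}\def\B{\mathcal B}\def\G{\mathcal G}\def\eps{\varepsilon}

\title{Note on Blackwell's theorem in first-passage percolation\\ and the perimeter of the Eden model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The profile of first-passage percolation on $\Z^d$ is the measure on the time axis with one atom at the passage time from the origin to each vertex. The shape theorem gives the mass of $[0,t]$, and is the counterpart of the elementary renewal theorem.

We prove the counterpart of Blackwell's theorem, in every dimension $d\ge2$, for weights with a density and finite moments of all orders. Almost surely, the number of vertices reached during $(t,t+h]$ is asymptotic to $d|\B|ht^{d-1}$, where $\B$ is the limit shape. It follows that in every dimension the perimeter of the Eden cluster with $n$ vertices is almost surely asymptotic to $d|\B|^{1/d}n^{(d-1)/d}$. We also obtain Blackwell's theorem for the reach function of Hammersley and Welsh. Nothing is assumed about $\B$.

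The main step excludes persistent oscillations of the profile. It rests on an exchange of weight between neighbouring pieces of a geodesic.
\end{abstract}

\section{Introduction}

\subsection{The profile of first-passage percolation}

Fix $d\geq2$. We treat the bond and site models on $\Z^d$ together. The \emph{cells} are the edges in the bond model and the vertices in the site model. A step from $x$ to a neighbour $y$ \emph{uses} the cell $\{x,y\}$ in the first case and the cell $y$ in the second. The cells carry i.i.d.\ weights $\tau_e$, and we assume throughout that
\[
\tau_e \text{ has a density on $(0,\infty)$ and finite moments of all orders.}
\]
The weight of a path is the sum of the weights used by its steps. The passage time $T(x,y)$ is the least weight of a path from $x$ to $y$, and a path achieving it is a \emph{geodesic}. Write $T(x)=T(0,x)$ and $B(t)=\{x:T(x)\le t\}$. The \emph{profile} is the measure
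\[
N(I)=\#\{x\in\Z^d: T(x)\in I\},\qquad I\subset\R .
\]
At large distances $T$ is close to a deterministic norm $g$. Its unit ball $\B$ is the limit shape, $|\B|$ is the volume of $\B$, and $\mu=g(1,0,\dots,0)$ is the time constant; see \cite{ADH}. The shape theorem gives $N([0,t])\sim|\B|t^d$. The subject of this note is whether that relation can be differentiated.

\subsection{What this note proves}

\begin{itemize}[itemsep=0pt]
\item The profile satisfies an almost sure local limit theorem, in windows of any fixed length (Theorem~\ref{thm:main}).
\item The perimeter of the Eden model satisfies a strong law of large numbers in every dimension, with an identified constant (Theorem~\ref{thm:eden}).
\item The increments of the point-to-hyperplane reach function converge (Theorem~\ref{thm:reach}).
\end{itemize}

Our question is an analogue of one treated for the vertical profile of a labelled tree by Chapuy and Marckert \cite{CM}. They read the label as a time, in which an enlarged profile has a Markov description. They gain one derivative in a limit theorem by bounding increments, through moment expansions in which the marked vertices must come in pairs. Here the label of a vertex is its passage time, and the derivative to be gained is that of $N([0,t])$. A Markov property in the label is used in Sections~\ref{sec:bad} and~\ref{sec:markov}, and a similar pairing in Section~\ref{sec:pairs}. The exact formulas available for trees have no analogue on $\Z^d$, so the increment bounds require different arguments.

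\section{Renewal theorems and related questions}

\subsection{The local limit theorem}

For $d=1$, each half-line carries a renewal process, and Blackwell's theorem \cite{Bl} gives the limit of $\E N((t,t+h])$. For $d\geq2$ the corresponding statement holds almost surely.

\begin{theorem}\label{thm:main}
Almost surely, for every $h>0$,
\[
\lim_{t\to\infty}\frac{N((t,t+h])}{t^{d-1}}=d\,|\B|\,h .
\]
\end{theorem}

Estimates on the distance between $T$ and $g$ cannot suffice here, since they also hold for integer weights, for which the conclusion is false. One has to show that distant parts of the front do not advance in phase.

\subsection{The Eden model}

The Eden model \cite{Eden} starts from $A_1=\{0\}$, and $A_{n+1}$ is obtained by adding to $A_n$ a uniformly chosen outside neighbour. The number $P_n$ of these neighbours is the perimeter. In the bond version one crosses a uniformly chosen edge leaving $A_n$, and $P_n$ counts these edges. The two chains are the jump chains of $B(t)$ in the site and bond models with exponential weights of mean one \cite{Ri}. Let $\B$ be the corresponding limit shape.

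\begin{theorem}\label{thm:eden}
For both versions and every $d\ge2$, almost surely $P_n/n^{(d-1)/d}\to d\,|\B|^{1/d}$.
\end{theorem}

The exponent $(d-1)/d$ was predicted in the physics literature, see Leyvraz \cite{Le}. Bouch \cite{Bo} proved an upper bound with a larger exponent. The closest earlier work is that of Damron, Hanson and Lam \cite{DHL}. They showed that the boundary of $B(t)$ has size $O(t^{d-1})$ for most times. For all large times they noted the bound $O(t^{d-1/2}\log t)$, and obtained $t^{d-1}(\log t)^{C}$ under an unproved uniform curvature condition. (The planar exponential limit shape was recently shown to be strictly convex \cite{OAI}, which we do not use.) Manin, Rold\'an and Schweinhart \cite{MRS} record as open the conjecture that $P_n$ is of order $n^{(d-1)/d}$ with high probability. Theorem~\ref{thm:eden} is the sharp form of that prediction.

\subsection{The reach function}

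Hammersley and Welsh \cite{HW} introduced first-passage percolation as a generalized renewal theory, with reach functions in the role of the renewal function. The point-to-hyperplane reach function is
\[
Y(t)=\E\max\{x_1: x\in B(t)\}.
\]
The elementary renewal theorem $Y(t)/t\to1/\mu$ is classical \cite{SW,ADH}. We know of no earlier version of Blackwell's theorem for $Y$, even in the plane.

\begin{theorem}\label{thm:reach}
In the bond model, $Y(t+h)-Y(t)\to h/\mu$ as $t\to\infty$, for every $h>0$.
\end{theorem}

\subsection{Long windows and short windows}

The three theorems come from one statement about a general source. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(t^{-p})$ for every $p$. Our bounds are uniform, so polynomially many such events may be intersected. Time intervals $I$ are of the form $(u,u']$, and $D(I)=N(I)/|I|$. We write $|x|$ for the $\ell^1$ norm, and $c,C$ for positive constants that may change from line to line.

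Let $O=O_t$ be a deterministic nonempty set of vertices in $[-t^3,t^3]^d$. From now on $T(x)=\min_{y\in O}T(y,x)$, and $B$, $N$, $D$ are defined from this function.

\begin{proposition}\label{prop:general}
Suppose that, for some deterministic $a=a(t)\ge ct$, w.o.p.
\begin{equation}\label{eq:H}
|D(I)-a|\le Ct^{-1/20}a\quad\text{for all } I\subset[t-t^{19/20},t+t^{19/20}]\text{ with }|I|\ge t^{7/8}.
\end{equation}
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item W.o.p., $|D(I)-a|\le C|I|^{-1/9}a$ for all $I\subset[t-t^{1/4},t+t^{1/4}]$ with $|I|\ge1$.
\item There is $\delta_0>0$, depending only on $d$ and the weight law, such that for every $\delta\in(0,\delta_0]$ and $\eps>0$, w.o.p.\ $|N((t,t+\delta])-a\delta|\le\eps a$.
\end{enumerate}
\end{proposition}

Part (i) is geometric and is proved in Section~\ref{sec:long}. It still allows the profile to oscillate with a bounded period. Part (ii), which excludes this, is the main point and is proved in Section~\ref{sec:short}.

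\subsection{Some questions}

We expect Theorem~\ref{thm:main} to hold for all atomless laws with enough moments, but our proof uses the density. It also gives no useful rate.

It is conjectured in \cite{MRS} that the Betti numbers of $A_n$, divided by $n^{(d-1)/d}$, converge. Our method does not decide this. It identifies the limit of the perimeter because the perimeter is the rate of growth of the volume.

\section{Proof of the estimate on long windows}\label{sec:long}

We first outline the method. Away from rare bad regions, $B(s+L)$ is close to the parallel set $B(s)+L\B$. By an inequality of Kneser \cite{Kn}, the surface area of a parallel set cannot increase quickly with the radius, however irregular the set is. This bounds the increments of the profile from one side, with errors that are summable over dyadic scales.

\subsection{Distance to the norm}

Since the weights have no atom at $0$, Chernoff's bound and a count of paths give $c_0>0$ such that, for all $m\ge1$,
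\begin{equation}\label{eq:path}
\P(\text{some self-avoiding $m$-step path with a given endpoint has weight}<c_0m)\le e^{-m}.
\end{equation}
In particular geodesics exist. Moreover $B(2t)$ lies w.o.p.\ within distance $Ct$ of $O$, hence in $Q=[-t^4,t^4]^d\cap\Z^d$, and $\E[(\#B(2t))^2]\le t^C$.

The next lemma is a weak form of results of Kesten \cite{Ke93} and Alexander \cite{Al}. We include a proof, along the lines of \cite{Al,Te}, in order to cover the site model and our moment assumption.

\begin{lemma}\label{lem:rate}
For every $p$, with probability $1-O(n^{-p})$ we have $|T(x,y)-g(y-x)|\le Cn^{3/4}$ for all $|x|,|y|\le n$.
\end{lemma}

\begin{proof}
The function $f(x)=\E T(0,x)$ is subadditive, has the symmetries of the lattice, and is at most $C|x|$. The norm is defined by $g(x)=\lim f(kx)/k\le f(x)$, and it is nondegenerate by \eqref{eq:path}.

Let $|x|\le n$ and $b=n^{1/10}$. Let $\tilde T$ be the passage time from $0$ to $x$ for the weights $\tau_e\wedge b$, using only self-avoiding paths with at most $nb/c_0$ steps. By \eqref{eq:path} and the moment assumption, $\tilde T=T(0,x)$ with probability $1-O(n^{-p})$, so the two means differ by $o(1)$. As a function of the variables $(\tau_e\wedge b)/b$, the time $\tilde T$ is concave, with Euclidean Lipschitz constant at most $b\sqrt{nb/c_0}=Cn^{13/20}$.

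Talagrand's inequality \cite{Ta} states that a concave $1$-Lipschitz function of independent $[0,1]$-valued variables differs from its median by more than $u$ with probability at most $4e^{-u^2/4}$. Hence
\begin{equation}\label{eq:conc}
\P(|T(0,x)-f(x)|>n^{2/3})=O(n^{-p})\qquad\text{for }|x|\le n .
\end{equation}

Now let $|x|=n$ be large and $m=\lceil n^{3/4}\rceil$. With high probability the geodesic from $0$ to $2x$ has at most $Cn$ steps. Cut it into $K\le Cn/m$ pieces with at most $m$ steps each. Applying \eqref{eq:conc} at the scales $2n$ and $m$, with a union bound, we obtain vectors $z_1,\dots,z_K$ such that
\[
|z_i|\le m,\qquad \sum z_i=2x,\qquad \sum f(z_i)\le f(2x)+Cn^{3/4}.
\]
The polytope of all $\lambda\in[0,1]^K$ with $\sum(\lambda_i-\frac12)(z_i,f(z_i))=0$ is nonempty. A vertex of it has at most $d+1$ fractional coordinates, so the $z_i$ with $\lambda_i=1$ add up to $x+O(m)$. Subadditivity gives $f(x)\le \frac12f(2x)+Cn^{3/4}$. Iterating, we get $f(x)\le g(x)+C|x|^{3/4}$. The lemma follows from \eqref{eq:conc} and a union bound.
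\end{proof}

\subsection{Bad vertices near the front}\label{sec:bad}

Let $L$ be an integer larger than a suitable constant $L_0$. Put $R=L^2$ and $\Lambda_x=\{y:|y-x|\le R\}$. The \emph{inner cells} of $\Lambda_x$ are those used by steps that end at distance less than $R$ from $x$. Let $W_x$ be their total weight and let $\alpha_x=\min_{\Lambda_x}T$. Then $T(x)\le\alpha_x+W_x$.

Call $x$ \emph{good} if $T(y,x)>3L$ whenever $|y-x|=R$, and
\[
\big|T(y,x)\wedge3L-g(x-y)\wedge 3L\big|\le L^{4/5}\qquad\text{for all }y\in\Z^d.
\]
The first condition can be tested on paths that never return to distance $R$. When it holds, the numbers $T(y,x)\wedge3L$ involve only inner cells. So goodness depends only on the inner cells of $\Lambda_x$. By \eqref{eq:path} and Lemma~\ref{lem:rate}, a vertex is bad with probability $O(L^{-p})$ for every $p$. Define
\[
\beta(s,L)=\#\{x\in Q \text{ bad}:\alpha_x\le s+2L,\ T(x)>s\},\qquad
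M(u)=\sup_{|u'-u|\le2\sqrt t}N((u',u'+1]).
\]

\begin{lemma}\label{lem:bad}
W.o.p., for all integers $s\in[t/2,3t/2]$ and $L\in[L_0,t/4]$, and all $u\in[s,s+2L]$,
\[
\beta(s,L)\le CL^{-1}M(u)+\sqrt t .
\]
\end{lemma}

\begin{proof}
If $L>t^{1/(8d)}$, then w.o.p.\ $Q$ contains no bad vertex. Assume $L\le t^{1/(8d)}$, and put
\[
\pi(v)=\mathbf 1_{v\le s+2L}\,\P(0\text{ is bad},\ W_0>s-v).
\]
Fix one residue class of vertices of $Q$ modulo $2R+1$. The corresponding balls $\Lambda_x$ are disjoint. We first reveal all cells that are inner to none of them. We then open the balls in the order in which they are reached. To find the next one, minimize the weight over paths from $O$ stopped on first meeting an unopened ball, breaking ties in a fixed way. These paths use only revealed cells, so the next centre $x$ and its time $\alpha_x$ are known before the inner cells of $\Lambda_x$ are revealed.

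Let $\chi_x$ be the indicator that $x$ is bad, $\alpha_x\le s+2L$ and $\alpha_x+W_x>s$. Its conditional mean just before $\Lambda_x$ is opened is $\pi(\alpha_x)$. Since $1+(e-1)\pi\le e^{2\pi}$, we get $\E\exp\sum_x(\chi_x-2\pi(\alpha_x))\le1$. So w.o.p.\ this sum is at most $t^{1/8}$. Each $\alpha_x$ equals $T(y)$ for some $y\in\Lambda_x$, and summing over the classes gives
\[
\beta(s,L)\le(2R+1)^d\Big(2\sum_y\pi(T(y))+t^{1/8}\Big).
\]
The vertices with $T(y)<s-\sqrt t$ contribute at most $\#Q\cdot\P(W_0>\sqrt t)\le1$ to the last sum. The others contribute at most
\[
M(u)\,\E[2L+2+W_0\,;\,0\text{ is bad}],
\]
which is $M(u)\,O(L^{-p})$ for every $p$, by Cauchy--Schwarz. Finally $(2R+1)^d\le CL^{2d}\le Ct^{1/4}$.
\end{proof}

\subsection{A one-sided bound on increments}

\begin{lemma}\label{lem:incr}
There is $w_0$ such that w.o.p., for all $|u-t|\le t^{19/20}$, $w\in[w_0,t^{7/8}]$ and $w_1,w_2\in[w,2w]$,
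\[
D((u,u+w_2])\le(1+Cw^{-1/9})\,D((u-w_1,u])+Cw^{-2}M(u)+Cw^{-1}\sqrt t .
\]
\end{lemma}

\begin{proof}
Let $L=\lceil w^{10/9}\rceil$, $s=\lfloor u\rfloor-L$ and $b=u-s\in[L,L+1)$. For $z\in\R^d$ put $\rho(z)=\min_{y\in B(s)}g(z-y)$, and let $V(r)$ be the volume of $\{\rho\le r\}$.

We recall Kneser's argument. Assign each $z$ to its nearest point of $B(s)$ for the norm $g$, breaking ties by a fixed order. By the triangle inequality, the set assigned to $y$ is star-shaped about $y$. Polar coordinates in each of these sets give
\begin{equation}\label{eq:kneser}
V(r)=\int_0^r v^{d-1}\phi(v)\,dv\qquad\text{with $\phi$ nonincreasing.}
\end{equation}

Let $\kappa=\max_{[-1,1]^d}g$, and let $x\notin B(s)$ be good. We have $T(x)-s\le T(y,x)$ for every $y\in B(s)$. We also have $T(x)-s\ge T(y',x)$, where $y'$ is the first vertex outside $B(s)$ on the geodesic to $x$, and $\rho(x)\le g(x-y')+\kappa$. Therefore
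\[
\big|(T(x)-s)\wedge3L-\rho(x)\wedge3L\big|\le L^{4/5}+\kappa .
\]
Put $\eta=2L^{4/5}$. Comparing each vertex with the unit cube around it, we obtain, if $w_0$ is large,
\begin{align*}
N((u,u+w_2])&\le V(b+w_2+\eta)-V(b-\eta)+\beta(s,L),\\
N((u-w_1,u])&\ge V(b-\eta)-V(b-w_1+\eta)-\beta(s,L).
\end{align*}
In the second line we used that $0<\rho(x)\le2L$ implies $\alpha_x\le s<T(x)$.

The two ranges of radii are adjacent. By \eqref{eq:kneser}, the mean of $V'$ over the later one is at most $1+Cw/L$ times its mean over the earlier one. Both $w/L$ and $\eta/w$ are $O(w^{-1/9})$, and Lemma~\ref{lem:bad} concludes the proof.
\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:general}(i)}

Let $I$ have length $w\in[w_0,t^{7/8}]$ and lie within distance $\frac12t^{19/20}$ of $t$. Place to its left consecutive intervals of lengths $2w,4w,\dots$, stopping at the first whose length is at least $t^{7/8}$. Apply Lemma~\ref{lem:incr} at each junction and \eqref{eq:H} to the last interval. This bounds $D(I)$ from above. The same construction to the right of $I$ bounds $D(I)$ from below. The errors form geometric series and $a\ge ct$, so
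\begin{equation}\label{eq:chain}
|D(I)-a|\le C(w^{-1/9}+t^{-1/20})\,a+Cw^{-2}\sup_{\operatorname{dist}(u,I)\le4t^{7/8}}M(u).
\end{equation}

Let $M_j$ be the supremum of $N((u,u+1])$ over $|u-t|\le jt^{9/10}$. Applied to $I=(u,u+w]$ with $w$ constant, \eqref{eq:chain} gives $M_j\le Cwa+Cw^{-1}M_{j+1}$ for $1\le j\le t^{1/40}$. Choose $w$ so that the last coefficient is at most $1/2$. Since $M_j\le\#Q$, iteration gives $M_1\le Ca$.

This proves (i) for $1\le|I|\le w_0$. For longer $I\subset[t-t^{1/4},t+t^{1/4}]$, the supremum in \eqref{eq:chain} is at most $M_1$ and $t^{-1/20}\le |I|^{-1/9}$, so (i) follows from \eqref{eq:chain}.\qed

\section{Proof of the estimate on short windows}\label{sec:short}

Again we begin with the method. Lowering one weight on the geodesic to $x$ by $\delta$ moves $T(x)$ by exactly $\delta$. If this operation nearly preserves probability, the profile is nearly invariant under that shift. It fails to do so only when the geodesic has an excess of cells whose weight can be raised by $\delta$.

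We show that with such an excess, many pieces of length $\ell$ stay geodesics after far more than $\log\ell$ of their cells are raised. This multiplies the probability by more than any power of $\ell$ per piece. But a geodesic is determined by its endpoints, for which there are only polynomially many choices, and this gives a contradiction.

Some of the ingredients are standard. Modifying weights along a geodesic goes back to \cite{BK}. Two-valued decompositions of a law appear in \cite{AGKW}, and in planar first-passage percolation in \cite{DHHX}. Exchanges between parts of a path are used for self-avoiding walks in \cite{DGHM}, building on the pattern arguments of \cite{Ke63}.

\subsection{Two-valued weights and the Markov property}\label{sec:markov}

Fix $q>0$ with $4d\sqrt{2q}\le e^{-1}$, and put $\theta=q/(1-q)<1$. Let $\varphi$ be the density of the weights and $\psi(v)=\min(\varphi(v),\varphi(v+\delta))$. Translation is continuous in $L^1$, so there is $\delta_0\le1$ such that $\int\psi\ge1-q$ for all $\delta\le\delta_0$. Fix such a $\delta$. Constants may now depend on it.

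Since $\varphi\ge q\psi+(1-q)\psi(\cdot-\delta)$, the weights can be sampled as follows, independently for each cell.
\begin{itemize}[itemsep=0pt]
\item With probability $\int\psi$ the cell is \emph{tunable}. It receives a base value $\sigma_e$ with density proportional to $\psi$, and an independent \emph{state}. The state is \emph{low} with probability $q$, and then $\tau_e=\sigma_e$. Otherwise it is \emph{high}, and $\tau_e=\sigma_e+\delta$.
\item Otherwise $\tau_e=\sigma_e$ is drawn from the remaining part of $\varphi$.
\end{itemize}
Changing one state from high to low multiplies probabilities by $\theta$. The base values have a density. So almost surely, for every choice of states, distinct finite sets of cells have distinct weights. Geodesics are then unique, apart from their starting point in $O$ in the site model, which plays no role.

Call a configuration \emph{regular} if every self-avoiding path starting in $Q$ with $m\ge\log^2t$ steps uses at least $m/2$ high cells. A cell fails to be high with probability at most $2q$, and $(2d)^m2^m(2q)^{m/2}\le e^{-m}$. Thus the configuration is regular w.o.p.

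Put $L=t^{1/(4d)}$ and $s=t-L$. A cell is \emph{old} if it is used by a step starting in $B(s)$. Let $\G$ be generated by all base values, the set of tunable cells, the set $B(s)$, and the states of the old cells. The event $\{B(s)=A\}$ depends only on cells used by steps starting in $A$. This gives the Markov property: given $\G$, the remaining states are independent and have their original law. The values of $T$ on $B(s)$ are $\G$-measurable. Define
\[
\bar N(I)=\E[N(I)\mid\G],\qquad I_j=(t+j\delta,t+(j+1)\delta].
\]

Fix an integer $j_0\ge1/\delta$. The following $\G$-measurable properties hold w.o.p., with constants independent of $j_0$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item Every cell within distance $1$ of $Q$ has $\sigma_e+\delta\le\sqrt L$. Along every self-avoiding path starting in $Q$ with $m\ge L$ steps, the base values add up to at least $cm$.
\item The conditional probability that the configuration is not regular is at most $t^{-5d}$.
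\item $\bar N(I_j)\le Ca$ for $|j|\le j_0+1$, and for both signs
\[
\Big|\frac1{j_0}\sum_{j=1}^{j_0}\bar N(I_{\pm j})-a\delta\Big|\le C(j_0\delta)^{-1/9}a .
\]
\end{enumerate}
Property (a) follows from the moment assumption and from \eqref{eq:path} for the base values. It forces $B(2t)\subset Q$ whatever the states are. By Markov's inequality, an event that holds w.o.p.\ has, w.o.p., conditional failure probability at most $t^{-5d}$. This gives (b). It also gives (c), by Proposition~\ref{prop:general}(i) and $\#Q\le Ct^{4d}$.

For the rest of this section we condition on $\G$ and assume (a)--(c). All terms $o(1)$ are uniform in this conditioning.

\subsection{Marked vertices come in pairs}\label{sec:pairs}

\begin{lemma}\label{lem:pairs}
For every integer $p\ge1$, $\ \E[(N(I_0)-\bar N(I_0))^{2p}\mid\G]\le C_p(aL^d)^p$.
\end{lemma}

\begin{proof}
By (a), if $T(x)\le s+2L$, then the geodesic to $x$ makes at most $CL$ steps after its last vertex in $B(s)$. So the event $\{T(x)\in I_0\}$ is decided by minimizing over paths of at most $CL$ steps from $B(s)$ to $x$. It depends only on states within distance $CL$ of $x$. Let $X_x$ be its indicator minus its conditional probability.

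Expand $(\sum_xX_x)^{2p}$ as a sum over $2p$ marked vertices, and join two marks when their neighbourhoods of dependence meet. The expectation factorizes over the components, and vanishes if a mark is alone. Hence only configurations with $k\le p$ components contribute.

Bound the factor of each component by $\E[|X_x|\mid\G]$ for one of its marks. The sum of this quantity over $x$ is at most $2\bar N(I_0)\le Ca$. Each other mark has at most $C_pL^d$ positions. The contribution is therefore at most $C_pa^kL^{d(2p-k)}$. Since $L^d=t^{1/4}\le a$, this is largest for $k=p$, when the marks are paired.
\end{proof}

\subsection{Free cells}

Let $\M$ be the measure on pairs $(x,\omega)$ given by $a^{-1}$ times the product of the counting measure on $Q$ and the conditional law of the states $\omega$. Let $\Omega_j$ be the set of pairs with $T(x)\in I_j$. Then $\M(\Omega_j)=\bar N(I_j)/a\le C$ for $|j|\le j_0+1$.

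We shall use the scales
\[
y_k=\lceil k\log k\,\log\log k\rceil,\qquad \ell_{15}=1,\qquad \ell_k=y_k^3\,\ell_{k-1}\quad(k\ge16).
\]
They satisfy $\log\ell_k\sim3k\log k=o(y_k)$, while $\sum 1/y_k$ diverges. Let $\mathcal K$ be the set of integers in $[\log\log t,\sqrt{\log t}\,]$, and let $n=2\ell_{\max\mathcal K}^2$. For large $t$ and $k\in\mathcal K$,
\begin{equation}\label{eq:scales}
n=t^{o(1)},\qquad 2\ell_k\text{ divides }n,\qquad \min(\ell_k,n/\ell_k)\ge\log^2t,\qquad \sum_{k\in\mathcal K}\frac1{y_k}\to\infty .
\end{equation}

For $(x,\omega)\in\Omega_j$, let $\gamma$ be the geodesic from $O$ to $x$, and let $e_1,\dots,e_n$ be its last $n$ cells, in order. They exist and are not old. Indeed, by (a), the vertices of an old cell are reached by time $s+\sqrt L$, whereas $T(x)-n\sqrt L>s+\sqrt L$. We identify $e_i$ with its index $i$, and we only ever change the states of these cells.

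Lowering a high index keeps $\gamma$ the geodesic and decreases $T(x)$ by $\delta$. Raising a low index may change the geodesic.

\begin{definition}
A low index is \emph{free} if $\gamma$ remains the geodesic when it is raised. A nonempty interval $K\subset\{1,\dots,n\}$ is \emph{tight} if some self-avoiding path from $O$ to $x$, of weight less than $T(x)+\delta$, uses exactly those $e_i$ with $i\notin K$. A low index is \emph{$r$-free} if it lies in no tight interval with fewer than $r$ elements. A \emph{gap} is a maximal interval of indices containing no free index.
\end{definition}

\begin{lemma}\label{lem:tight}
A low index is free if and only if it lies in no tight interval. As long as $\gamma$ remains the geodesic, the $r$-freeness of $i$ is unaffected by changing indices at distance at least $r$ from $i$.
\end{lemma}

\begin{proof}
A low index $i$ fails to be free exactly when some self-avoiding path $\gamma'$ from $O$ to $x$ avoids $e_i$ and has weight less than $T(x)+\delta$. A tight interval containing $i$ provides such a path.

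Conversely, suppose $\gamma'$ is given. Let $z'$ be its first vertex on the part of $\gamma$ after $e_i$. Let $z$ be the last earlier vertex of $\gamma'$ that lies on $\gamma$, or the start of $\gamma'$ if there is none. Follow $\gamma$ up to $z$ (omitting this part if $z\notin\gamma$), then $\gamma'$ up to $z'$, then $\gamma$. This path is self-avoiding. It is no heavier than $\gamma'$, since portions of $\gamma$ are geodesics. The cells of $\gamma$ that it omits are consecutive and include $e_i$, so $i$ lies in a tight interval.

For the second claim, consider a path that uses all $e_i$ with $i\notin K$. The difference between its weight and that of $\gamma$ does not involve these cells. So the tightness of $K$ does not depend on their states.
\end{proof}

Let $H$ and $F$ be the numbers of high and free indices. The key estimate is the following.

\begin{lemma}\label{lem:key}
For $|j|\le j_0$ and fixed $\eps\in(0,1)$, we have $\M(\Omega_j\cap\{F>\theta H+\eps n\})=o(1)$.
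\end{lemma}

\subsection{Proof of Lemma~\ref{lem:key}}

\subsubsection{Choice of a scale}

For $k\in\mathcal K$ put
\[
\Gamma_k=\int_{\Omega_{j-1}}\frac1n\sum_{\text{gaps }U:\ |U|\ge\ell_{k-1}}\min(|U|,4\ell_k)\ d\M .
\]
Fix a gap $U$ and sum its term over $k$. The scales with $\ell_k\le|U|$ contribute at most $8|U|$. At most one further scale contributes, and it gives at most $|U|$. The gaps are disjoint, so $\sum_k\Gamma_k\le9\M(\Omega_{j-1})\le C$. By \eqref{eq:scales}, some $k\in\mathcal K$ satisfies
\begin{equation}\label{eq:choice}
y_k\Gamma_k\le C\Big(\sum_{k'\in\mathcal K}1/y_{k'}\Big)^{-1}=o(1).
\end{equation}
Fix this $k$, and write $y=y_k$, $r=\ell_{k-1}$ and $\ell=\ell_k=ry^3$.

Cut $\{1,\dots,n\}$ into $n/\ell$ \emph{pieces} of length $\ell$, and group them into consecutive pairs. The partner of a piece $J$ is denoted by $J'$. Let $H_J$ and $G_J$ be the numbers of high and $r$-free indices in $J$. In a regular configuration $H_J\ge\ell/2$. Call $J$ \emph{loaded} if the configuration is regular and
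\[
\frac{G_J}{H_J}\ge\max\Big(\theta+\frac\eps2,\ \frac{G_{J'}}{H_{J'}}\Big).
\]
Free indices are $r$-free. So if $F>\theta H+\eps n$, at least $\eps n/(2\ell)$ pieces satisfy $G_J\ge\theta H_J+\eps\ell/2$. In a regular configuration, each such piece is loaded or has a loaded partner. Thus
\begin{equation}\label{eq:loaded}
\text{a regular configuration with $F>\theta H+\eps n$ has at least $\eps n/(4\ell)$ loaded pieces.}
\end{equation}

\subsubsection{Few pieces can be raised in many ways}

Call an ordered $y$-tuple of distinct low indices of $J$ \emph{admissible} if, after all of them are raised, the portion $J$ of $\gamma$ is still the geodesic between its own two endpoints. Put
\[
Z_J=\frac{\#\{\text{admissible tuples of }J\}}{\theta^y(H_J+y)^y}.
\]
We claim that for every fixed $x$ and every fixed set $\mathcal J$ of pieces,
\begin{equation}\label{eq:entropy}
\E\Big[\mathbf 1_{T(x)\in I_j}\prod_{J\in\mathcal J}Z_J\ \Big|\ \G\Big]\le(2\ell+1)^{dn/\ell}.
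\end{equation}

To see this, choose an admissible tuple in each $J\in\mathcal J$ and raise all of them, obtaining $\omega'$. The probability is multiplied by $\theta^{-y|\mathcal J|}$, and each $J\in\mathcal J$ now has $H'_J=H_J+y$ high cells. So the left side of \eqref{eq:entropy} is the expectation, over $\omega'$, of the sum of $\prod_{J\in\mathcal J}(H'_J)^{-y}$ over all ways of obtaining $\omega'$.

In $\omega'$ every piece is the geodesic between its endpoints, because raising cells outside a piece can only penalize its competitors. So $\omega'$ and the sequence of endpoints determine the pieces. That sequence ends at $x$, and there are at most $(2\ell+1)^{dn/\ell}$ choices for it. Given the pieces, the raised tuples can be chosen in at most $\prod_{J\in\mathcal J}(H_J')^y$ ways, and they determine $\omega$. This proves \eqref{eq:entropy}.

Summing \eqref{eq:entropy} over $\mathcal J$ bounds the corresponding expectation of $\prod_J(1+Z_J)$ by $(2(2\ell+1)^d)^{n/\ell}$. By Markov's inequality and \eqref{eq:scales},
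\begin{equation}\label{eq:Z}
\sum_J\log(1+Z_J)\le C\,\frac n\ell\,\log\ell
\end{equation}
on $\Omega_j$, outside a set of $\M$-measure at most $\#Q\cdot e^{-n/\ell}=o(1)$.

\subsubsection{Exchanges between partner pieces}

Let $(x,\omega)\in\Omega_j$ and let $J$ be loaded. Then
\begin{equation}\label{eq:counts}
G_J\ge\theta\ell/2,\qquad H_{J'}\ge\ell/2,\qquad H_JG_{J'}\le G_JH_{J'}.
\end{equation}
Perform the following trial. Draw $u_1,\dots,u_y$ uniformly among the $r$-free indices of $J$, and $v_1,\dots,v_y$ uniformly among the high indices of $J'$, all independently. If two of these $2y$ indices are at distance less than $r$, the trial fails. By \eqref{eq:counts} this has probability at most $Cy^2r/\ell=C/y$.

Otherwise lower $v_1$, raise $u_1$, lower $v_2$, raise $u_2$, and so on. If some $u_m$ is not free when its turn comes, the trial is \emph{blocked at step $m$}, and it stops and fails. Until then $\gamma$ remains the geodesic. Let $p_J$ be the probability of failure. We claim that
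\begin{equation}\label{eq:fail}
\int_{\Omega_j}\sum_{J\text{ loaded}}p_J\,d\M\le C\,\frac n\ell\Big(\frac1y+y\Gamma_k\Big).
\end{equation}

Suppose that the trial is blocked at step $m$, and let $\omega'$ be the configuration just after $v_m$ is lowered. Then $(x,\omega')\in\Omega_{j-1}$, and the passage from $\omega$ to $\omega'$ multiplies probabilities by $\theta$. By Lemma~\ref{lem:tight} and the separation of the indices, the following hold in $\omega'$.
\begin{enumerate}[itemsep=0pt]
\item The index $v_m$ is free, since it has just been lowered.
\item The index $u_m$ is still $r$-free, but is not free. So it lies in a tight interval of length at least $r$, and hence in a gap of length at least $r$.
\item The indices $u_1,\dots,u_{m-1}$ are high. The indices $v_1,\dots,v_{m-1}$ are $r$-free, since each was free just after being lowered.
\end{enumerate}

Let $\Pi=H_J(\omega')\,G_{J'}(\omega')$. Given $x,J,m,\omega',u_m,v_m$, the third property leaves at most $\Pi^{m-1}$ choices for the earlier indices, and each choice determines $\omega$. One change of state affects the $r$-freeness of at most $2r$ indices. So, by \eqref{eq:counts}, with the counts on the right taken in $\omega$,
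\[
\Pi\le H_JG_{J'}+5ry\ell\le G_JH_{J'}\,(1+Cry/\ell).
\]
Since $m\le y$ and $ry^2\le\ell$, the probability of drawing a given sequence $u_1,v_1,\dots,u_m,v_m$ is
\[
(G_JH_{J'})^{-m}\le C\ell^{-2}\,\Pi^{-(m-1)}.
\]
Sum over the earlier indices, over $m\le y$ and over $J$. The blocked trials contribute to the left side of \eqref{eq:fail} at most
\[
\frac{Cy}{\theta\ell^2}\int_{\Omega_{j-1}}\#\{(u,v)\text{ in partner pieces}: v\text{ is free},\ u\text{ is in a gap of length}\ge r\}\,d\M .
\]
In such a pair, $u$ is within distance $2\ell$ of a free index. A gap $U$ contains at most $\min(|U|,4\ell)$ such $u$, and each of them has at most $\ell$ choices of $v$. The integral is therefore at most $n\ell\,\Gamma_k$, which proves \eqref{eq:fail}.

\subsubsection{Conclusion}

After a successful trial $\gamma$ is still the geodesic, so $J$ is the geodesic between its endpoints. This remains true when $v_1,\dots,v_y$ are raised back, since they lie outside $J$. Hence $(u_1,\dots,u_y)$ is admissible. For large $t$, a loaded piece with $p_J\le1/2$ therefore satisfies
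\[
Z_J\ge\frac12\Big(\frac{G_J}{\theta(H_J+y)}\Big)^y\ge\frac12\Big(\frac{1+\eps/2}{1+2y/\ell}\Big)^y\ge e^{\eps y/4}.
\]
When \eqref{eq:Z} holds there are only $o(n/\ell)$ such pieces, because $\log\ell=o(y)$.

Consider a regular configuration that satisfies \eqref{eq:Z} and $F>\theta H+\eps n$. By \eqref{eq:loaded}, it has at least $\eps n/(8\ell)$ loaded pieces with $p_J>1/2$. By \eqref{eq:fail} and \eqref{eq:choice}, these configurations have $\M$-measure $o(1)$ in $\Omega_j$. Those that violate \eqref{eq:Z} have measure $o(1)$, and by (b) so do those that are not regular. This proves Lemma~\ref{lem:key}.\qed

\subsection{End of the proof of Proposition~\ref{prop:general}(ii)}

Let $|j|\le j_0$. Lowering the index $i$ is a bijection from $\Omega_{j+1}\cap\{i\text{ is high}\}$ onto $\Omega_j\cap\{i\text{ is free}\}$. It multiplies $\M$ by $\theta$ and decreases $H$ by one. Writing $\mathbf 1_{H\ge1}=\sum_{i\text{ high}}1/H$, we obtain
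\[
\M(\Omega_{j+1}\cap\{H\ge1\})=\int_{\Omega_j}\frac{F}{\theta(H+1)}\,d\M .
\]
By (b), the configurations that are not regular have measure $O(t^{-d})$. They include those with $H=0$, and on them the integrand is at most $n/\theta=t^{o(1)}$.

In a regular configuration $H\ge n/2$. The integrand is then at most $2/\theta$, and at most $1+2\eps/\theta$ if $F\le\theta H+\eps n$. Since $\eps$ is arbitrary in Lemma~\ref{lem:key}, we conclude that
\[
\bar N(I_{j+1})\le\bar N(I_j)+o(a).
\]
Up to $o(a)$, the number $\bar N(I_0)$ thus lies between the two averages in (c). Hence
\[
|\bar N(I_0)-a\delta|\le C(j_0\delta)^{-1/9}a+o(a).
\]
Given $\eps>0$, choose $j_0$ so that this is at most $\eps a/2$ for large $t$. By Lemma~\ref{lem:pairs} and Markov's inequality, $|N(I_0)-\bar N(I_0)|>\eps a/2$ has conditional probability $O(t^{-3p/4})$ for every $p$. Since (a)--(c) hold w.o.p., the proof is complete.\qed

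\section{Proof of the three theorems}

Let $\rho_O(x)=\min_{y\in O}g(x-y)$. By \eqref{eq:path}, Lemma~\ref{lem:rate} and a union bound, w.o.p.
\begin{equation}\label{eq:macro}
\big|T(x)\wedge2t-\rho_O(x)\wedge2t\big|\le Ct^{3/4}\qquad\text{for all }x .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $O=\{0\}$. By \eqref{eq:macro}, $N([0,u])=|\B|u^d+O(t^{d-1/4})$ for $u\le3t/2$. So \eqref{eq:H} holds with $a=d|\B|t^{d-1}$. By Proposition~\ref{prop:general}(ii) and the Borel--Cantelli lemma, almost surely, for every rational $\delta\in(0,\delta_0]$,
\[
N((m\delta,(m+1)\delta])\sim d|\B|(m\delta)^{d-1}\delta\qquad\text{as the integer } m\to\infty .
\]
Approximate $(t,t+h]$ from inside and from outside by unions of such intervals, and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eden}]
Take exponential weights, and let $P(t)$ be the perimeter of $B(t)$, which is its jump rate. The holding times, each multiplied by the corresponding rate, form an i.i.d.\ sequence $\xi_1,\xi_2,\dots$ of exponential variables of mean one. By Cram\'er's bound and Borel--Cantelli, almost surely
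\[
\xi_{m+1}+\dots+\xi_{m'}\sim m'-m\qquad\text{as }m'\to\infty,\text{ uniformly over } m'-m\ge(m')^{1/3}.
\]
Fix $h>0$ and put $\nu=N((t,t+h])$. The integral $\int_t^{t+h}P(u)\,du$ lies between a sum of $\nu-1$ and a sum of $\nu+1$ consecutive $\xi_i$, with indices of order $t^d$. By Theorem~\ref{thm:main}, $\nu$ is of order $t^{d-1}$, so the integral is asymptotic to $\nu$.

One jump changes the perimeter by at most $2d$, so the integral differs from $hP(t)$ by at most $2dh\nu$. Therefore
\[
\limsup_{t\to\infty}\Big|\frac{P(t)}{d|\B|t^{d-1}}-1\Big|\le2dh .
\]
Let $h\to0$, and use $\#B(t)\sim|\B|t^d$ to pass to the jump chain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reach}]
Take $O=[-t^3,t^3]^d\cap\Z^d$ and $a=2d(2t^3)^{d-1}/\mu$. By the symmetries of $g$, a vertex that faces one side of the cube at distance $m$ has $\rho_O=m\mu$. Only $O(t^{3(d-2)+2})=o(a)$ vertices lie within distance $Ct$ of a face of codimension two. Hence $\#\{0<\rho_O\le u\}=au+O(a)$ for $u\le2t$, and \eqref{eq:macro} gives \eqref{eq:H}. Proposition~\ref{prop:general}(ii) and the second moment bound on $\#B(2t)$ yield
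\[
\E N((t,t+\delta])\sim a\delta\qquad\text{for }\delta\le\delta_0 .
\]

Let $b_m$ be the passage time from $0$ to the hyperplane $\{x_1=m\}$, so that $Y(t)=\sum_{m\ge1}\P(b_m\le t)$. By \eqref{eq:path}, paths with more than $Ct$ steps contribute $o(1)$ to $Y(t+\delta)$ and to $\E N((t,t+\delta])$.

Consider a vertex $x$ that faces one side of the cube at distance $m\le Ct$, and is farther than $2Ct$ from all faces of codimension two. W.o.p., $T(x)\in(t,t+\delta]$ if and only if the passage time from $x$ to the hyperplane of that side lies in $(t,t+\delta]$. This passage time has the law of $b_m$. For each $m$ there are $(1+o(1))\mu a$ such vertices, uniformly in $m$. Thus
\[
\E N((t,t+\delta])=(1+o(1))\,\mu a\,\big(Y(t+\delta)-Y(t)\big)+o(a).
\]
This proves the theorem for $h\le\delta_0$. The general case follows by adding increments.
\end{proof}

\end{document}
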